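\documentclass[12pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\m}{\mathfrak m}
\newcommand{\cO}{\mathcal O}

\title{Little Pappus Implies Little Desargues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1905, Hessenberg derived the axiom of Desargues from the axiom of Pappus. Both axioms have a \emph{little} affine form, in which the carrier lines are parallel, and it is an old question whether the implication persists for these forms. We prove that it does: every affine plane satisfying the little Pappus axiom is a translation plane. No finiteness, order, topology, or collineation is assumed. The proof studies the holonomy of parallel projections among a few parallel lines, one of which is chosen to measure the failure of a configuration to close.
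\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

A closure axiom asserts that certain incidences in a plane force one more, and the implications among such axioms are a classical subject in the foundations of geometry. The best known is Hessenberg's theorem that Pappus implies Desargues~\cite{Hessenberg}. The affine closure axioms were compared by Klingenberg~\cite{Klingenberg}; see also the monograph of Pickert~\cite{Pickert} and the historical survey of Pambuccian and Schacht~\cite{PS}. We consider the following two.

\begin{itemize}
\item \emph{Little Pappus.} Let $A_1,A_2,A_3$ be distinct points of a line, and $B_1,B_2,B_3$ distinct points of another line parallel to it. If $A_1B_2\parallel A_2B_1$ and $A_2B_3\parallel A_3B_2$, then $A_1B_3\parallel A_3B_1$.
\item \emph{Little Desargues.} Let $A_1B_1,A_2B_2,A_3B_3$ be distinct parallel lines. If $A_1A_2\parallel B_1B_2$ and $A_2A_3\parallel B_2B_3$, then $A_1A_3\parallel B_1B_3$.
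\end{itemize}

Little Desargues holds exactly in \emph{translation planes}, those whose translations act transitively on points. Since the translations of such a plane commute, little Desargues implies little Pappus. The converse has been a long-standing open problem.

The closest earlier results concern finite projective planes. Gleason~\cite{Gleason} proved that a finite \emph{Fano plane}, in which every quadrangle has collinear diagonal points, is Desarguesian. L\"uneburg~\cite{Luneburg} and Kegel and L\"uneburg~\cite{KL} extended this work to finite projective planes satisfying the little Reidemeister condition. These theorems rest on finite group theory and allow the line at infinity to vary. For arbitrary planes, Banakh's recent book lists even the special case of affine planes in which all parallelograms have parallel diagonals as open \cite[Problem~50.2.1]{Banakh}.

We settle the problem in general.

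\begin{theorem}[Little Hessenberg theorem]
\label{thm:main}
Every affine plane satisfying the little Pappus axiom satisfies the little Desargues axiom.
\end{theorem}

A projective plane is \emph{Moufang} if the removal of any line leaves a translation plane. The theorem therefore has the following consequence, whose last assertion answers \cite[Problem~50.2.4]{Banakh}.

\begin{corollary}
\label{cor:projective}
A projective plane is Moufang if and only if it satisfies the little Pappus axiom for every choice of the line at infinity. In particular, every Fano plane is Moufang.
\end{corollary}

Our starting point is Gleason's: the parallel projections between two parallel lines form a group, and the groups attached to three parallel lines permute. Little Desargues says that a closed chain of such projections is the identity as soon as it has a fixed point. To replace finiteness, we use the failure of a configuration to close as a construction. The gap determines a new parallel line, and we pass to a smallest quotient of the resulting permutation group in which the gap survives. This first gives the hexagon condition of web geometry~\cite{BB}.

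\begin{theorem}[Hexagon theorem]
\label{thm:hexagon}
In an affine plane satisfying the little Pappus axiom, any three parallel classes satisfy the hexagon condition.
\end{theorem}

The hexagon condition extends each triangle to a grid. Unless all parallelograms have parallel diagonals, the grids give a coloring of segments that is invariant under projection (Proposition~\ref{prop:halving}). We use it to show that the group of any three parallel lines is locally nilpotent, and then that it is abelian.

Section~\ref{sec:preliminaries} introduces the groups, and Section~\ref{sec:quotients} studies their quotients. Section~\ref{sec:hexagon} proves Theorem~\ref{thm:hexagon}, and Section~\ref{sec:grids} constructs the coloring. Sections~\ref{sec:commutation} and~\ref{sec:boolean} treat the two cases of Theorem~\ref{thm:main}.

\subsection*{AI Disclosure}
The proofs and the text were produced by an AI system. They have not been checked with a proof assistant.

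\section{Preliminaries}
\label{sec:preliminaries}

We fix an affine plane satisfying little Pappus. After stating our conventions on groups, we translate the axiom into a property of permutations and describe the group of three parallel lines.

\subsection{Group-Theoretic Conventions}

Permutations act on the left. We put $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$. Operators on an abelian normal subgroup are written as exponents, so that $w^{g-1}=[w,g]$. A transitive abelian permutation group is regular and contains every self-map of the set that commutes with it. We use these two facts without comment.

We also need three standard theorems.
\begin{itemize}
\item A group that is the product of two abelian subgroups has abelian derived subgroup (It\^o~\cite{Ito}).
\item In a soluble group, the left Engel elements form a locally nilpotent normal subgroup (Gruenberg; see \cite[12.3.3]{Robinson}). Here $g$ is \emph{left Engel} if, for every $h$, some iterated commutator $[h,g,\ldots,g]$ is trivial.
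\item A minimal normal subgroup of a locally nilpotent group is central (Mal'cev and McLain; see \cite[12.1.6]{Robinson}).
\end{itemize}

\subsection{Parallel Projections}

Choose distinct directions $P,Q$. Let $I$ and $X$ be the sets of lines of directions $P$ and $Q$, and write $(i,x)$ for the point $i\cap x$. For $i,j\in I$ and a direction $d\ne P$, define a permutation $\alpha_{ij}(d)$ of $X$ by requiring the $d$-line through $(j,x)$ to contain $(i,\alpha_{ij}(d)x)$. Then:
\begin{enumerate}[label=\textup{(S\arabic*)}]
\item $\alpha_{ij}(d)\alpha_{jk}(d)=\alpha_{ik}(d)$.
\item For $i\ne j$, the set $G_{ij}=\{\alpha_{ij}(d):d\ne P\}$ is a transitive abelian group.
\end{enumerate}
To verify (S2), let $u,v$ be distinct nonidentity elements of $G_{ij}$. Little Pappus, applied to the points $x,vx,ux$ on $j$ and $uvx,ux,vx$ on $i$, gives $uvx=vux$. Thus $G_{ij}$ is a transitive set of commuting permutations, and so it equals the regular group that it generates. The incidence axioms also give:
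\begin{enumerate}[label=\textup{(T)}]
\item For $d\ne P,Q$, $i\in I$, and $x,y\in X$, there is a unique $j\in I$ with $\alpha_{ji}(d)x=y$.
\end{enumerate}

If all the $G_{ij}$ coincide, then each of their elements $g$ defines a translation $(i,x)\mapsto(i,gx)$. Since $P$ is arbitrary, Theorem~\ref{thm:main} will follow from
\begin{equation}
\label{eq:goal}
G_{ij}=G_{ik}\qquad\text{for all distinct }i,j,k\in I.
\end{equation}

Let $d\ne P,Q$ and $i\ne j$. Define directions $\chi(i,j)$ and $\chi'(i,j)$, depending on $d$ and symmetric in $i,j$, by
\[
\alpha_{ij}(\chi(i,j))=\alpha_{ij}(d)^{-1},
\qquad
\alpha_{ij}(\chi'(i,j))=\alpha_{ij}(d)^2 .
\]
Any segment of direction $d$ between $i$ and $j$ is a diagonal of a parallelogram with sides of directions $P,Q$, and the other diagonal has direction $\chi(i,j)$. Interchanging $P$ and $Q$ defines $\chi(x,y)$ for distinct $x,y\in X$, and the same parallelogram shows that
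\begin{equation}
\label{eq:transfer}
\chi(x,\alpha_{ij}(d)x)=\chi(i,j).
\end{equation}
Similarly, a segment of direction $Q$ between $i$ and $j$ is a diagonal of a parallelogram with sides of directions $P,d$, whose other diagonal has direction $\chi'(i,j)$. By symmetry between $P$ and $d$, this direction depends only on the two $d$-lines. Hence \emph{$\chi'$ is preserved by the permutation of $I$ obtained by projecting one $Q$-line onto another along $d$.}

\subsection{The Group of Three Lines}

A \emph{system} is any family of permutations $\alpha_{ij}(d)$ of a set $X$ satisfying (S1) and (S2). Its \emph{group} $G$ is the permutation group generated by the $G_{ij}$. Every $G$-invariant equivalence relation on $X$ gives a \emph{quotient system}. We keep the same letters for the images of elements and subgroups in a quotient. Property (T) will be used only in the plane itself.

For a triple $t=\{i,j,k\}$ of indices of a system, put
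\[
a_d=\alpha_{ji}(d),\quad b_d=\alpha_{ki}(d),\qquad
A=G_{ij},\quad B=G_{ik},\quad C=G_{jk}.
\]
Let $G_t=\langle A,B\rangle$ and $M_t=[A,B]$. Part (ii) below is essentially Gleason's observation~\cite{Gleason}. Part (iv) is an instance of the connection between triple factorizations and radical rings, which goes back to Sysak; see~\cite{AFG}.

\begin{lemma}
\label{lem:three}
The following hold, and remain true after permuting $i,j,k$.
\begin{enumerate}
\item The commutator $\kappa(d,e):=[a_d,b_e]$ is symmetric in $d,e$.
\item $G_t$ is the product of any two of $A,B,C$, and $M_t$ is abelian.
\item The maps $\xi_g:A\to M_t$, $a\mapsto[a,g]$, for $g\in G_t$, form a group under pointwise multiplication. This group is invariant under conjugation of values by $G_t$.
\item The element $\kappa(d,e)^{a_f-1}$ is symmetric in $d,e,f$. The operators $a-1$, for $a\in A$, form an ideal $\m_{ij}$ of the commutative ring $\cO_t$ of endomorphisms of $M_t$ generated by $G_t$.
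\end{enumerate}
\end{lemma}

\begin{proof}
The elements $a_db_d^{-1}$ and $a_eb_e^{-1}$ of $C$ commute. Multiplying this relation by $a_d^{-1}a_e^{-1}$ on the left and by $b_db_e$ on the right gives (i).

Since $C=\{a_eb_e^{-1}\}$, we have $AB=AC$. Permuting indices and taking inverses gives $AB=AC=BC=BA$. Now (ii) follows from It\^o's theorem.

Let $\Xi$ be the set of maps in (iii). We have $\xi_{gg'}=\xi_{g'}\xi_g^{\,g'}$ and $\xi_a=1$ for $a\in A$. Hence $\Xi$ is $A$-invariant and consists of the maps $\xi_{b_e}$. If $a_h=a_ea_f$, then (i) and the identity $[aa',b]=[a,b]^{a'}[a',b]$ give
\begin{equation}
\label{eq:cocycle}
\xi_{b_h}=\xi_{b_e}^{\,a_f}\,\xi_{b_f}.
\end{equation}
Thus $\Xi\,\xi_{b_f}^{-1}=\Xi^{a_f}=\Xi$, and $\Xi$ is a group. The formula for $\xi_{gg'}$ now gives its invariance under $G_t$.

Interchanging $e$ and $f$ in \eqref{eq:cocycle} gives $\kappa(d,e)^{a_f-1}=\xi_{b_f}(a_d)^{a_e-1}$, which is the asserted symmetry. The $\kappa(d,e)$ generate $M_t$, so the same equation shows that $\xi_{b_f}\mapsto a_f-1$ is a well-defined $\cO_t$-linear map $\Xi\to\cO_t$. Its image is an ideal.
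\end{proof}

For $g$ in one of $A,B,C$, part (iii) shows that
\[
K_t(g):=\{[g,h]:h\in G_t\}
\]
is a normal subgroup of $G_t$, and that $gK_t(g)$ is the conjugacy class of $g$. If $g\ne1$, its conjugates have no fixed points. Therefore
\begin{equation}
\label{eq:gap}
gx\notin K_t(g)x\qquad(g\ne1,\ x\in X).
\end{equation}
By (i), the three elements $\alpha_{pq}(d)$ of the triple give the same subgroup, denoted $K_t(d)$. Let $N_t(d)$ be the normal closure of $\kappa(d,d)$ in $G_t$; it does not depend on the ordering of $t$. By (iv),
\begin{equation}
\label{eq:KN}
K_t(d)^{\alpha_{pq}(d)-1}=N_t(d)^{\m_{pq}}
\qquad(p\ne q\text{ in }t).
\end{equation}

\begin{definition}
The triple $t$ is \emph{special at $d$, with axis $jk$}, if $N_t(d)\subseteq G_{jk}$. It is \emph{balanced at $d$, with center $i$}, if $a_db_d$ has a fixed point.
\end{definition}

The group $M_t\cap C$ is the centralizer of $C$ in $M_t$, so it is normal in $G_t$. In the plane, if $\chi(i,j)=\chi(i,k)=f$, then
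\begin{equation}
\label{eq:defect}
a_db_d^{-1}a_d^{-1}b_d=\alpha_{jk}(d)\alpha_{jk}(f)\in G_{jk},
\end{equation}
and so $t$ is special. By \eqref{eq:transfer}, this applies to every balanced triple of the plane.

\begin{lemma}
\label{lem:special}
Let $t$ be special at $d$, with axis $jk$. Then $\alpha_{jk}(d)$ centralizes $K_t(d)$. Put $N^+=K_t(d)^{a_d-1}$. If $n\ne1$ generates $N_t(d)$ as a normal subgroup of $G_t$, then $nx\notin N^+x$ for every $x\in X$.
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{eq:KN}, which also gives $N^+=n^{\m_{ij}}$. Suppose $nx\in N^+x$. Regularity of $G_{jk}$ gives $n\in N^+$. Since $\m_{ij}=-\m_{ij}$, we have $n=n^{1-a}$ for some $a\in A$, and hence $n=1$.
\end{proof}

\section{Quotients of Four-Line Systems}
\label{sec:quotients}

We now add a fourth line. Throughout this section, the system has indices $0,1,2,3$. By Lemma~\ref{lem:three}(ii), its group is $G=G_{ij}G_{ik}G_{il}$ for every ordering $i,j,k,l$ of the indices. In particular, if $N\subseteq G_{jk}$ is normal in $G_{ijk}$, then its normal closure in $G$ is
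\begin{equation}
\label{eq:closure}
N\,[N,G_{jkl}]\subseteq G_{jkl}.
\end{equation}

\subsection{Critical Elements}

\begin{definition}
An element $\delta=\alpha_{ij}(d)\ne1$ is \emph{critical} if it is trivial in every proper quotient.
\end{definition}

Any $\alpha_{ij}(d)\ne1$ becomes critical in some quotient: by Zorn's lemma, there is a maximal invariant equivalence relation separating a given point from its image. If $\delta$ is critical, there is a least nontrivial invariant equivalence relation. We call its classes \emph{blocks}, and write $L$ for the normal subgroup fixing every block. Thus $\delta\in L$. This notation is used whenever a critical element has been fixed.

\begin{lemma}
\label{lem:critical}
Let $\delta=\alpha_{ij}(d)$ be critical.
\begin{enumerate}
\item Every nontrivial normal subgroup of $G$ contained in $L$ has the blocks as its orbits.
\item Modulo $L$, all $\alpha_{kl}(d)$ lie in $G_{ij}$. In particular, $N_t(d)\subseteq L$ for every triple $t$.
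\item If $U\subseteq L$ is a nontrivial abelian normal subgroup of $G$, then each element of $C_L(U)$ acts on each block as an element of $U$. Hence $C_L(U)$ is abelian.
\item If some $N_t(d)$ is nontrivial, then $\delta$ is not central in $G$, and no nonidentity element of $L$ lies in the center of the group of a triple.
\item If $\{0,1,2\}$ is balanced at $d$ with center $0$, and $\delta$ is $\alpha_{32}(d)$ or $\alpha_{30}(d)$, then all $\alpha_{kl}(d)$ are central modulo $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
The orbits of a normal subgroup form an invariant equivalence relation. This proves (i), and (iii) follows. By Lemma~\ref{lem:three}(i),
\[
[\alpha_{ki}(d),\alpha_{ji}(e)]=[\alpha_{ki}(e),\delta^{-1}].
\]
So in any quotient in which $\delta$ is central, all $\alpha_{kl}(d)$ lie in $G_{ij}$. This proves (ii) and the first assertion of (iv).

Let $\zeta\in L\setminus\{1\}$ be central in $G_{pqr}$, and let $l$ be the fourth index. Then $\zeta\in G_{pq}\cap G_{pr}$, so $[\zeta,G_{pl}]=K_{pql}(\zeta)=K_{prl}(\zeta)$ is normal in $G$. By (i) and \eqref{eq:gap}, it is trivial. Thus $\zeta$ is central in $G$ and lies in $G_{ij}$. By (i), $\delta$ is a power of $\zeta$, a contradiction. This proves (iv).

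For (v), work modulo $L$ and put $a=\alpha_{10}(d)$. By (ii) and regularity, $\alpha_{20}(d)=a^{-1}$. If $\delta=\alpha_{32}(d)$, then $\alpha_{30}(d)=a^{-1}$. Otherwise $\alpha_{30}(d)=1$, and $a\in G_{03}$ by (ii). In both cases $a$ lies in $G_{01}\cap G_{02}\cap G_{03}$, and every $\alpha_{kl}(d)$ is a power of $a$.
\end{proof}

\subsection{Abelian Normal Subgroups}

The next lemma compares the additive structures that two different triples put on one group $G_{ij}$.

\begin{lemma}
\label{lem:operators}
Let $G_t$ act on an abelian group $W$, and suppose that the operators $g-1$, for $g\in A$, form a ring of endomorphisms of $W$, not necessarily unital. Let $a\in A$ centralize $K=K_t(a)$, and let $\kappa,\kappa'\in K$.
\begin{enumerate}
\item If $W$ has no involution, then $(\kappa-1)(\kappa'-1)=0$ on $W$.
\item If $W$ has exponent $2$, then $\kappa^8=1$ on $W$.
\end{enumerate}
\end{lemma}

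\begin{proof}
Write $\kappa=[a,g]$ and $\kappa'=[a,g']$, and choose $g''$ with $\xi_{g''}=\xi_g\xi_{g'}$. Then $u^gu^{-1}u^{g'}=u^{g''}$ for all $u\in A$. If $p$ is an integral Laurent polynomial with $p(1)=1$, then the operator $p(a)$ is induced by some $u\in A$. Since $\langle a\rangle K$ is abelian, we obtain the operator identity
\[
p(a\kappa)\,p(a\kappa')=p(a)\,p(a\kappa\kappa').
\]
Taking $p(T)=2-T$ gives $2a(\kappa-1)(\kappa'-1)=0$, which proves (i).

For (ii), take $p(T)=T+T^{-1}-1$ and $\kappa'=\kappa$, and put $\lambda=\kappa^2$. In characteristic two the identity becomes
\[
(1+a)(1+\lambda)(1+a\lambda)=0 .
\]
Put $y=1+a$ and $w=1+\lambda$. The equations for $\lambda$ and $\lambda^{-1}$ read $yw(y+aw)=0$ and $yw(y+w)=0$. Their sum gives $y^2w^2=0$, and then the second gives $yw^3=0$. This holds for every square $\lambda$ in the normal subgroup $K$, so we may replace $a$ by its conjugate $a\lambda$. Thus also $(y+aw)w^3=0$, and $w^4=0$.
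\end{proof}

\begin{lemma}
\label{lem:central-action}
Fix a critical element. Suppose that $t=\{0,1,2\}$ is both special and balanced at $d$, with axis $12$ and center $0$. Assume that $N=N_t(d)\ne1$ and $K=K_t(d)\subseteq L$. Put $\beta=\alpha_{12}(d)$, and let $V$ be the normal closure of $N$ in $G$.
\begin{enumerate}
\item If $V$ is abelian, then it has no involution.
\item $V$ contains a nontrivial abelian normal subgroup of $G$ centralized by $[\beta,G]$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:closure}, $V=NK'$, where $K'=[N,G_{123}]\subseteq M_{123}$. Put $W=V$ if $V$ is abelian, and $W=[V,V]\subseteq M_{123}$ otherwise. The operators $g-1$, for $g\in G_{12}$, vanish on $N$ and form a ring on $M_{123}$. They therefore form a ring on $W$ and on its $G$-invariant subgroups. Thus Lemma~\ref{lem:operators} applies to these subgroups, with the element $\beta$ of $G_t$.

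Suppose that $W$ has an involution, and let $U$ be its subgroup of elements of order at most two. For $\kappa\in K$, the element $\kappa^8$ centralizes $U$, so $\kappa^{16}=1$ by Lemma~\ref{lem:critical}(iii). Restrict the system to $t$ and pass to the quotient by the orbits of $N^+$. By Lemma~\ref{lem:special}, $N$ remains nontrivial. It is now central, and both $a=\alpha_{10}(d)$ and $\beta$ centralize $K$. Let $q$ be the exponent of $K$, an even number. Then $a^q$ is central, since $[a^q,g]=[a,g]^q$. As $t$ is balanced, $a^{-2}\beta$ has a fixed point. At that point $\beta^{q/2}$ agrees with an element of $a^qN$. This element is central, so it lies in $G_{12}$ and equals $\beta^{q/2}$. Hence $K^{q/2}=1$, a contradiction.

Return to the four-line system. We have shown that $W$ has no involution, which proves (i) and gives
\begin{equation}
\label{eq:square-zero}
(\kappa-1)(\kappa'-1)=0\quad\text{on }W\qquad(\kappa,\kappa'\in K).
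\end{equation}
Suppose first that $W\cap M_{123}$ contains a nontrivial normal subgroup $U$ of $G$. On $U$, the element $\beta$ commutes with $G_{123}$. Since $G=G_{123}G_t$, the groups $[\beta,G]$ and $K$ induce the same operators on $U$. Their fixed subgroup is nontrivial by \eqref{eq:square-zero}, and it is normal in $G$.

Otherwise $V=W$ is abelian. Put $\eta=\beta-1$. The subgroups $V^\eta=(K')^\eta$ and $V^{\eta^2}$ lie in $M_{123}$ and are normal in $G_{123}$. Their conjugates under $G$ are therefore the images of $\beta\kappa-1$ and $(\beta\kappa-1)^2$, respectively, for $\kappa\in K$. By \eqref{eq:square-zero},
\[
(\beta\kappa-1)^2=\bigl(\eta+2\beta(\kappa-1)\bigr)\eta .
\]
So the normal closure of $V^{\eta^2}$ lies in $M_{123}$ and must be trivial. It follows that $\eta^2=0$ and $(\kappa-1)\eta=0$ on $V$. Thus $\beta$ centralizes the normal closure of $V^\eta$. If that closure is trivial, then $\beta$ centralizes $V$. This proves (ii).
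\end{proof}

\subsection{Two Triples with a Common Axis}

\begin{lemma}
\label{lem:dichotomy}
Fix a critical element. Let $n\ne1$ belong to $L\cap G_{12}\cap M_{012}\cap M_{123}$, and let $V$ be its normal closure in $G$. Then $V\subseteq G_{012}\cap G_{123}$, and one of the following holds.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item $V\subseteq G_{12}$, and $V$ is a minimal normal subgroup of $G$.
\item $V$ contains a nontrivial normal subgroup of $G$ centralized by $[G,G]$, and the group $L\cap[G,G]\supseteq V$ is abelian.
\end{enumerate}
\end{lemma}

\begin{proof}
The inclusion follows from \eqref{eq:closure}. Put $E=G_{12}$, and let $t$ be either of the two triples. If $v=eg\in G_t$, with $e\in E$ and $g$ in another of the three factors, then $[v,E]=K_t(g)$. Hence $W=[V,E]$ and $U=[W,E]$ are normal in both triple groups, and so in $G$. Both lie in $M_{012}\cap M_{123}$.

Suppose $U\ne1$. On $W$, the group $E$ commutes with $G$. If $e\in E$ and $g\in G_{012}\cup G_{123}$, then $(e-1)g=e'-1$ on $W$ for some $e'\in E$, by Lemma~\ref{lem:three}(iv). Thus
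\[
(e-1)gg'=g'(e-1)g=(e-1)g'g\qquad(g'\in G).
\]
So $[G,G]$ centralizes $U$, and Lemma~\ref{lem:critical}(iii) gives (B).

If $U=1$, then one of $W,V$ is nontrivial and centralizes $E$, so it lies in $E$. By Lemma~\ref{lem:critical}(i) and regularity, every nontrivial normal subgroup of $G$ inside $E\cap L$ equals $E\cap L$. Since $n\in E\cap L$, we obtain (A).
\end{proof}

\section{The Hexagon Theorem}
\label{sec:hexagon}

We return to the plane. In this section, $t=\{0,1,2\}$ is balanced at $d\ne Q$ with center $0$. We put
\[
a=\alpha_{10}(d),\qquad b=\alpha_{20}(d),\qquad \beta=ab^{-1},
\]
and fix $x$ with $abx=x$. Write $K=K_t(d)$ and $N=N_t(d)$; recall that $N\subseteq G_{12}$. The hexagon with center $(0,x)$ has vertices
\[
(0,ax),\quad(1,ax),\quad(1,x),\quad(0,bx),\quad(2,bx),\quad(2,x).
\]
Its first five sides have directions $Q,P,d,Q,P$. The hexagon condition asks that the sixth have direction $d$, that is, $bax=x$. Since $N\subseteq G_{12}$, this is equivalent to $[a,b]=1$. (If the lines $1$ and $2$ coincide, the hexagon closes trivially.)

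\begin{proposition}
\label{prop:squares}
We have $[a^2,b]=[a,b^2]=1$.
\end{proposition}

\begin{proof}
By symmetry it suffices to show that $z=a^2ba^{-2}b^{-1}\in N$ is trivial. Suppose not. By (T), there is a line $3$ such that $c=\alpha_{30}(d)$ maps $a^2x$ to $ax$. Then $\delta=\alpha_{32}(d)=cb^{-1}$ agrees with $z$ at $ba^2x$, so $3\ne2$. Also $3\ne0,1$, since $a^2\ne1$. The triple $\{0,1,3\}$ is balanced, because $ac$ fixes $a^2x$, and hence it is special with axis $13$.

Pass to a quotient of the system on $0,1,2,3$ in which $\delta$ is critical. There $z\ne1$. Moreover $[a,c]\ne1$, since otherwise $ac$ fixes $x$, giving $cx=bx$ and $\delta=1$. By Lemma~\ref{lem:critical}(v), all $\alpha_{kl}(d)$ are central modulo $L$. In particular, $\sigma=ab$ lies in $L$.

Lemma~\ref{lem:central-action} applies to both triples. For $j=2,3$, it gives a nontrivial abelian normal subgroup $U_j\subseteq L$ with $[\alpha_{1j}(d),G]\subseteq C_L(U_j)$. If $U_2\cap U_3\ne1$, put $\Sigma=C_L(U_2\cap U_3)$. Otherwise $U_2$ lies in the abelian group $C_L(U_3)$, and we put $\Sigma=C_L(U_2)$. In either case $\Sigma$ is an abelian normal subgroup containing $[\alpha_{12}(d),G]$ and $[\alpha_{13}(d),G]$. It therefore contains $K_{012}(d)=[a,G_{12}]$ and $K_{013}(d)=[a,G_{13}]$. Hence $a$, $\beta$, and $\sigma$ are central modulo $\Sigma$, and
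\[
\theta(s)=\sigma s\sigma^{-1}s^{-1}
\]
is an endomorphism of $\Sigma$ commuting with $G$. It preserves the stabilizer $\Sigma_x$, since $\sigma x=x$.

Given $s\in\Sigma$, choose $g\in G_t$ with $gx=sx$. The elements $\theta(s)$ and $\sigma g\sigma^{-1}g^{-1}\in K$ both map $sx$ to $\sigma sx$. Thus $\theta(\Sigma)\subseteq K\Sigma_x$. By Lemma~\ref{lem:special}, $\sigma$ acts on $K$ as $a^2$, so
\[
\theta^2(\Sigma)\,x\subseteq N^+x.
\]
The block of $x$ contains $Nx$ and so is not contained in $N^+x$. By Lemma~\ref{lem:critical}(i), $\theta^2(\Sigma)=1$.

Consequently $\sigma$ centralizes a nontrivial normal subgroup $U$ of $G$, namely $\theta(\Sigma)$ or $\Sigma$. The abelian group $C_L(U)$ contains $\sigma$ and $K$, so $K^{a^2-1}=1$. Since $z\in N^{a+1}$, equation \eqref{eq:KN} gives $z^{\m_{01}}=1$. Thus $z$ commutes with $G_{01}$ and $G_{12}$, contrary to Lemma~\ref{lem:critical}(iv).
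\end{proof}

To remove the squares, we use the proposition in a second direction.

\begin{proof}[Proof of Theorem~\ref{thm:hexagon}]
Suppose that $m=ab^{-1}a^{-1}b\ne1$. Let $\pi_+$ and $\pi_-$ be the permutations of $I$ obtained by projecting the line $x$ along $d$ onto the lines $ax$ and $bx=a^{-1}x$. Then
\[
\pi_+(0)=1,\qquad \pi_-(0)=2,\qquad \pi_-(1)=0 .
\]
So the three $Q$-lines are balanced, and Proposition~\ref{prop:squares}, with $P,Q$ interchanged, shows that $\pi_+$ commutes with $\pi_-^2$.

Put $3=\pi_+(2)$, a line different from $1$ and $2$. The $d$-line through $(2,x)$ contains $(0,b^{-1}x)$ and $(3,ax)$. Hence $\delta=\alpha_{30}(d)$ agrees with $m$ at $b^{-1}x$, and $3\ne0$. The permutations $\pi_-$, $\pi_+$, and $\pi_+\pi_-^2$ preserve $\chi'$ and respectively map
\[
(1,0)\mapsto(0,2),\qquad(0,2)\mapsto(1,3),\qquad(0,1)\mapsto(2,3).
\]
So $\chi'$ takes a common value $g$ on these four pairs. For $k=0,3$ and $u=\alpha_{1k}(d)$, we obtain
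\[
\alpha_{12}(g)=\alpha_{1k}(d)^2\alpha_{2k}(d)^{-2}=u\beta u^{-1}\beta .
\]
Therefore $n=a\beta a^{-1}\beta^{-1}$ lies in $G_{12}\cap M_{012}\cap M_{123}$. It generates $N$ as a normal subgroup of $G_t$, and $n^a=n^{-1}$ by Proposition~\ref{prop:squares}.

Pass to a quotient in which $\delta$ is critical. Then $n\ne1$, and $[a,G]\subseteq L$ by Lemma~\ref{lem:critical}(v). Let $V$ be as in Lemma~\ref{lem:dichotomy}. It is abelian, and it has no involution by Lemma~\ref{lem:central-action}(i). Since $V\subseteq G_t$, we have $V^{(a-1)^2}\subseteq N^+$.

In case (A), minimality gives $n=v^4$ for some $v\in V$. Then $v^a=v^{-1}$, so $n=v^{(a-1)^2}\in N^+$. In case (B), $[a,G]$ centralizes $V$, so $a$ inverts every conjugate of $n$. Thus $V^4=V^{(a-1)^2}$ is a nontrivial normal subgroup of $G$ inside $N^+$, and $nx\in N^+x$ by Lemma~\ref{lem:critical}(i). Both conclusions contradict Lemma~\ref{lem:special}.
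\end{proof}

\section{Grids and the Invariant Coloring}
\label{sec:grids}

The direction $\chi$ can be read from two $P$-lines or from two $Q$-lines. We now use the hexagon theorem to show that it can also be read from two $d$-lines.

\subsection{Grids and Square Roots}

Fix $d\ne P,Q$. A \emph{grid} is a family of points $\Phi(m,n)=(i_m,x_n)$, for $m,n\in\mathbb Z$, such that $i_m\ne i_{m+1}$ and every $u_m=\alpha_{i_{m+1}i_m}(d)$ maps every $x_n$ to $x_{n+1}$.

Any $i_0\ne i_1$ and $x_0$ extend to a unique grid. Indeed, we must put $x_n=u_0^nx_0$, and the $d$-line through $(i_0,x_0)$ then determines the $i_m$. If one of $u_{m-1},u_m$ shifts the sequence $(x_n)$, the two agree at a term of it. They commute by Theorem~\ref{thm:hexagon}, so the other shifts the sequence too.

By \eqref{eq:transfer}, all $\chi(i_m,i_{m+1})$ and $\chi(x_n,x_{n+1})$ equal one direction $f$, the \emph{color} of the grid. The points with $m-n=k$ lie on a $d$-line $R_k$, and those with $m+n=l$ lie on an $f$-line $F_l$.

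Following~\cite{Banakh}, we call the plane \emph{Boolean} if every parallelogram has parallel diagonals.

\begin{lemma}
\label{lem:roots}
If the plane is Boolean, every $G_{ij}$ has exponent $2$. Otherwise, for any choice of $P,Q$, no $G_{ij}$ has an involution.
\end{lemma}

\begin{proof}
Suppose $\alpha_{i_1i_0}(c)^2=\alpha_{i_1i_0}(e)\ne1$. Fix $x_0$ and form the grid for the direction $c$. Invariance of $\chi'$ gives $\alpha_{i_2i_1}(e)=u_1^2$. Hence $\Phi(2,2)$ is the intersection of the line $x_2=\alpha_{i_1i_0}(e)x_0$ with the $e$-line through $\Phi(1,0)$. So $e$ determines $c$, the direction of $\Phi(0,0)\Phi(2,2)$. Thus a nonidentity element of $G_{ij}$ has at most one square root, and a group $G_{ij}$ with an involution has exponent $2$.

Geometrically, if one parallelogram with two sides on $i,j$ has parallel diagonals, then all of them do, and this happens exactly when $G_{ij}$ has exponent $2$. Two pairs of parallel lines of different directions always bound a parallelogram, so the property passes from one pair to all pairs.
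\end{proof}

\subsection{Halving a Grid}

For two $d$-lines $R,R'$, let $\rho_{R'R}$ denote the analogue of $\alpha_{ij}$ with $(d,P)$ in place of $(P,Q)$.

\begin{proposition}
\label{prop:halving}
Suppose that the plane is not Boolean. The color $f$ of a grid satisfies
\[
\rho_{R_1R_0}(f)^2=\rho_{R_1R_0}(Q).
\]
Consequently, every element of $G_{ij}$ is a square, and every $\alpha_{ij}(d)$ preserves the function $\chi$ on pairs in $X$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:roots}, $f\ne d$ and $R_1\ne R_{-1}$. The quadrilateral $\Phi(0,1)$, $\Phi(1,0)$, $\Phi(1,2)$, $\Phi(2,1)$ has sides of directions $f,P,f,Q$. Hence
\begin{equation}
\label{eq:double}
\rho_{R_1R_{-1}}(f)^2=\rho_{R_1R_{-1}}(Q).
\end{equation}
By uniqueness of square roots, $R_{-1}$ and $R_1$ determine the color.

We claim that every grid has the following property for all integers $k,l$.
\begin{quote}
$(*)$ Let $p=R_k\cap F_l$ and $q=R_k\cap F_{l+2}$. The $Q$-line through $p$ meets the $P$-line through $q$ on $R_{k+1}$, and the $P$-line through $p$ meets the $Q$-line through $q$ on $R_{k-1}$.
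\end{quote}
This is clear when $k+l$ is even. For $\varepsilon=\pm1$, the permutations of $R_k$ obtained by projecting to $R_{k+\varepsilon}$ and back commute, by (S2). For even $k+l$, the one using $P$ and $Q$ in the appropriate order sends $R_k\cap F_l$ to $R_k\cap F_{l+2}$, and the one using $P$ and then $f$ sends it to $R_k\cap F_{l-\varepsilon}$. Their commutation proves $(*)$ for odd $k+l$.

Let $\Phi'$ be the grid with $\Phi'(0,0)=R_0\cap F_1$ and $\Phi'(1,0)\in R_1$. By $(*)$, $R'_k=R_k$ for $|k|\le1$. So $\Phi'$ has color $f$ by \eqref{eq:double}, and $F'_0=F_1$. Apply $(*)$ to $\Phi'$ at $p=R'_1\cap F'_0=\Phi(1,0)$. Its second assertion gives $q=\Phi(2,1)$, and its first then gives $\Phi(2,0)\in R'_2$. Hence $R'_2=R_2$ and
\[
\Phi'(1,-1)=R_2\cap F_1 .
\]
Now apply $(*)$ to the grid $\Phi(m,-n)$ for the direction $f$, with $p=F_1\cap R_0$ and $q=F_1\cap R_2$. It gives $\Phi'(1,0)\in F_2$. Thus the quadrilateral
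\[
\Phi(1,1),\quad\Phi'(1,0),\quad\Phi'(0,0),\quad\Phi(1,0)
\]
alternates between $R_0$ and $R_1$ and has sides of directions $f,Q,f,P$. This proves the identity.

The three directions and the lines $R_0,R_1$ were arbitrary, so every element of every $G_{ij}$ is a square. Finally, a segment from $(j,x)$ to $(j,y)$ is the side $\Phi(1,0)\Phi(1,1)$ of a grid of color $\chi(x,y)$. By uniqueness of square roots, this color depends only on the $d$-lines through the two endpoints. It is therefore unchanged by projection along $d$.
\end{proof}

\section{Commutation in Non-Boolean Planes}
\label{sec:commutation}

In this section the plane is not Boolean. By \eqref{eq:transfer} and Proposition~\ref{prop:halving}, $\alpha_{ij}(d)$ preserves colors and moves each element of $X$ along a pair of the fixed color $\chi(i,j)$. It thus resembles a translation, with color in place of direction. The classical proof that translations of different directions commute will apply once we know that each color defines an equivalence relation.

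\subsection{Colors of Commutators}

Fix $d\ne P,Q$ and a direction $f$. Write $x\sim y$ if $x=y$ or $\chi(x,y)=f$. Fix a line $0$ and $x\in X$. For $y\in X$, let $h_y$ be the unique $\alpha_{j0}(d)$ with $h_yx=y$. For $y,w\sim x$, equations \eqref{eq:transfer} and \eqref{eq:defect} give
\begin{equation}
\label{eq:criterion}
y\sim w
\iff h_yh_w=h_wh_y
\iff h_yh_wx=h_wh_yx .
\end{equation}

\begin{lemma}
\label{lem:progression}
Let $u=\alpha_{10}(d)$ and $f=\chi(0,1)$.
\begin{enumerate}
\item If $y\sim u^jx$ for $j=0,1,2$, then $y\sim u^3x$.
\item If $H=\langle u,\alpha_{20}(d)\rangle$ and $z\in[H,H]^{u^6-1}$, then $zx\sim x$ and $zx\sim ux$ for every $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a grid, $u_0$ and $u_1$ commute, so \eqref{eq:defect} gives $u^2x\sim x$ for every $x$.

For (i), the elements $u=h_{ux}$ and $v=h_y$ commute by \eqref{eq:criterion}. Each of $w=u^2x$ and $w'=u^{-1}y$ is related by $\sim$ to all of $x,ux,y$. So $h_w$ and $h_{w'}$ commute with $u$ and $v$. On the orbit $\langle u,v\rangle x$ they therefore act as $u^2$ and $u^{-1}v$. By \eqref{eq:criterion}, $w\sim w'$, and applying $u$ proves (i).

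Taking $y=x$, we see that $u^{\pm j}$ moves every element to a related one for $j=1,2,3$. The same holds for its conjugates in $H$. For each such $j$ we can write
\[
z=[g,u^j]=(u^{-j})^g\,u^j,\qquad g\in[H,H],
\]
so $zx\sim u^jx$. Part (i), applied to $u^{-1}$ and $u^3x$, gives $zx\sim x$.
\end{proof}

\subsection{Local Nilpotence}

\begin{proposition}
\label{prop:nil}
For every triple $t$ of parallel lines, $G_t$ is locally nilpotent, and all elements of its three ideals $\m_{pq}$ are nilpotent.
\end{proposition}

\begin{proof}
Write $t=\{0,1,2\}$, $a=\alpha_{10}(d)$, $b=\alpha_{20}(d)$, and $\kappa=[a,b]$. We first prove
\begin{equation}
\label{eq:torsion}
\kappa^{(a^{24}-1)^3(b^{24}-1)}=1 .
\end{equation}
If $\chi(0,1)\ne\chi(0,2)$, Lemma~\ref{lem:progression}(ii) applies to $\kappa^{(a^6-1)(b^6-1)}$ with both colors. This element therefore fixes every $x$, and \eqref{eq:torsion} follows.

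Suppose that the two colors agree. Then $t$ is special, and $a,b$ act in the same way on $K_t(d)$. It suffices to show that
\[
z=\kappa^{(a^8-1)^2(a^6-1)}\in G_{12}
\]
is trivial. If not, choose a line $3$ such that $\delta=\alpha_{30}(d)$ maps $x$ to $zx$. Then $3\ne0$, and $3\ne1,2$ by \eqref{eq:gap}. Lemma~\ref{lem:progression}(ii) gives $zx\sim x,ax,bx$, so $\delta$ commutes with $a$ and $b$. Hence $N_{013}(d)=1$ and $\kappa=[a\delta^{-1},b\delta^{-1}]\in M_{123}$.

Pass to a quotient in which $\delta$ is critical; there $z\ne1$. Apply Lemma~\ref{lem:dichotomy} to $n=\kappa$. We claim that the action of $a^8$ on $V$ commutes with that of $G_{013}$.

In case (B), $[\delta,G]$ centralizes $V$ and $\delta$ fixes $\kappa$, so $\delta$ centralizes $V$. Then $a\in G_{01}$ acts as $a\delta^{-1}\in G_{13}$, proving the claim. In case (A), the operators $g-1$, for $g\in G_{01}$, form a ring on $V\subseteq G_{12}$, by Lemma~\ref{lem:three}(iii) applied to the factor $G_{12}$ of $G_t$. Also $a$ centralizes $K_{013}(d)$ by \eqref{eq:KN}. So Lemma~\ref{lem:operators} applies to $G_{013}$. By minimality, $V$ has exponent $2$ or has no involution. In the first case $[a^8,g]=[a,g]^8$ acts trivially for $g\in G_{013}$. In the second, the fixed subgroup of $K_{013}(d)$ in $V$ is nontrivial and is normal in $G=G_{12}G_{013}$, so it equals $V$. The claim follows.

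The group $V$ is generated by the $G_{013}$-conjugates of $\kappa$. By the claim, $V^{(a^8-1)^2}$ is generated by those of $\kappa^{(a^8-1)^2}\in G_{12}$, and so it is normal in $G$. It lies in $N^+$, because $V\subseteq G_t$. Lemmas~\ref{lem:special} and~\ref{lem:critical}(i) force it to be trivial. This contradicts $z\ne1$ and proves \eqref{eq:torsion}.

For $s=\alpha_{pq}(d)$ in $G_t$, equation \eqref{eq:KN} gives $M_t^{(s-1)^2}\subseteq N_t(d)$. Hence
\[
(s-1)^2(a^{24}-1)^3(b^{24}-1)=0\quad\text{in }\cO_t,
\]
and likewise for every ordering of $t$. Consider a homomorphism from $\cO_t$ to a field. Either $a,b,ab^{-1}$ all map to $1$, or among any two of their images one is a $24$th root of unity. In both cases all three are such roots. Since $d$ is arbitrary, the image of $\m_{pq}$ is a finite subring of the field. It does not contain $-1$, because $1+\m_{pq}$ consists of units, so it is zero. Thus $\m_{pq}$ lies in every prime ideal. The elements of $G_{pq}$ are therefore left Engel in $G_t$, and Gruenberg's theorem applies.
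\end{proof}

\subsection{Closing the Configurations}

\begin{proposition}
\label{prop:same-color}
If $\chi(0,1)=\chi(0,2)$, then $a=\alpha_{10}(d)$ and $b=\alpha_{20}(d)$ commute.
\end{proposition}

\begin{proof}
Let $f$ be the common color, and suppose that
\begin{equation}
\label{eq:two-ways}
m=ab^{-1}a^{-1}b=a\,(a^{-1})^b=(b^{-1})^{a^{-1}}\,b
\end{equation}
is nontrivial. Choose a line $3$ such that $\delta=\alpha_{30}(d)$ maps $x$ to $mx$. As before, $3\ne0,1,2$. The two factorizations give $mx\sim ax$ and $mx\sim bx$, so $\chi(3,1)=\chi(3,2)=f$. By \eqref{eq:defect}, $m=\alpha_{12}(d)\alpha_{12}(f)$ lies in $G_{12}\cap M_{012}\cap M_{123}$.

Pass to a quotient in which $\delta$ is critical; there $m\ne1$. Lemma~\ref{lem:dichotomy} gives a nontrivial abelian normal subgroup
\[
U\subseteq L\cap G_{012}\cap G_{123}
\]
on which $G$ induces a group $\overline G$ that is either abelian or a quotient of $G_{013}$. By Proposition~\ref{prop:nil}, $\overline G$ is locally nilpotent, and each element of $G_{10}\cup G_{12}\cup G_{13}$ acts unipotently on $U$. Thus the soluble group $U\rtimes\overline G$ is generated by left Engel elements and is locally nilpotent.

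A subgroup $U_0$ with $U_x\subseteq U_0\subseteq U$ that is normalized by $G_x$ gives an invariant equivalence relation with class $U_0x$. By minimality of the blocks, $U/U_x$ is therefore a simple $G_x$-module. By the Mal'cev--McLain theorem, $G_x$ acts trivially on it, and so fixes $\delta x\in Ux$. The map $gx\mapsto g\delta x$ is then well defined and commutes with $G$. It belongs to $G_{03}$ and equals $\delta$. This contradicts Lemma~\ref{lem:critical}(iv).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for non-Boolean planes]
By Proposition~\ref{prop:same-color} and \eqref{eq:criterion}, the relation $\sim$ is transitive for each color. If $\chi(0,1)\ne\chi(0,2)$, then \eqref{eq:two-ways} gives $mx\sim x$ for both colors and every $x$, so $m=1$. Hence $\kappa(d,d)=1$ for every triple and every $d$.

Given $d,e$, choose $h$ with $\xi_{b_h}=\xi_{b_d}\xi_{b_e}$. Symmetry of $\kappa$ gives
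\[
1=\kappa(h,h)=\kappa(d,d)\,\kappa(d,e)^2\,\kappa(e,e)=\kappa(d,e)^2 .
\]
By \eqref{eq:KN}, $a_d$ centralizes $\kappa(d,e)$, so $[a_d^2,b_e]=1$. Every element of $A$ is a square by Proposition~\ref{prop:halving}. Thus $A$ and $B$ commute, and \eqref{eq:goal} follows.
\end{proof}

\section{Boolean Planes}
\label{sec:boolean}

It remains to treat Boolean planes, where the coloring is constant. Here every $\alpha_{ij}(d)$ has square $1$. By (S1) and (T), for fixed $d\ne P,Q$ these elements commute and form a regular group. In particular $N_t(d)=1$. By \eqref{eq:KN}, $\kappa(d,e)$ commutes with $a_d,a_e,b_d,b_e$, so it has square $1$. Thus $M_t$ and $G_t/M_t$ have exponent dividing $2$, and $G_t$ is a locally finite $2$-group.

\begin{lemma}
\label{lem:boolean}
Let $p_j=(j,x_j)$, for $j=0,1,2$, be points on distinct $P$-lines and distinct $Q$-lines. Let $d,e,f$ be the directions of $p_0p_1$, $p_0p_2$, $p_1p_2$. Suppose that some line $3$ satisfies
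\[
\alpha_{30}(g)=\alpha_{21}(g)\qquad(g=d,e,f).
\]
Then $a_d=\alpha_{10}(d)$ and $b_e=\alpha_{20}(e)$ commute.
\end{lemma}

\begin{proof}
Suppose $\kappa(d,e)\ne1$, so that $d,e,f$ are distinct. Complete the parallelogram $p_0p_1p_4p_2$, and let $4$ be the $P$-line through $p_4$. The diagonal $p_0p_4$ has direction $f$.

For $g=e$ or $f$, let $\gamma_j=\alpha_{0j}(d)\alpha_{j0}(g)$, the projection from $0$ to $j$ along $g$ and back along $d$. Taking $d$ in place of $Q$ above, we see that the $\gamma_j$ form a regular group of exponent $2$. Let $w,w',w''$ be the points where $p_2p_4$, $p_1p_4$, $p_1p_2$ meet the line $0$. For $g=e$, both $\gamma_4$ and $\gamma_2\gamma_1$ send $w'$ to $w$. For $g=f$, both $\gamma_4\gamma_1$ and $\gamma_2$ send $w''$ to $w$. In either case
\[
\gamma_4=\gamma_1\gamma_2=a_da_gb_db_g=\kappa(d,g)\,a_db_da_gb_g=\kappa(d,g)\,\gamma_3 .
\]
Consequently,
\begin{equation}
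\label{eq:thin}
\alpha_{43}(d)\alpha_{43}(g)=\alpha_{30}(d)\,\gamma_4\,\alpha_{30}(g)=\kappa(d,g)
\qquad(g=e,f).
\end{equation}
In particular $4\ne3$, and the five lines are distinct. Let $G$ be the group of their system.

Since $\alpha_{30}(d)=a_db_d$, the group $K_t(d)$ is the same for all triples $t\subseteq\{0,1,2,3\}$. Let $\lambda$ be $\kappa(d,e)$ or $\kappa(d,f)$, and let $j\in\{0,1,2\}$. The subgroup $[\lambda,G_{3j}]$ is normal in $G_{3jk}$ for $k\in\{0,1,2\}\setminus\{j\}$, by Lemma~\ref{lem:three}(iv). By \eqref{eq:thin} it also equals $K_{3j4}(\lambda)$. So it is normal in $G$. In the quotient by its orbits, $\lambda$ commutes with $G_{3j}$, and by \eqref{eq:gap} it remains nontrivial if it was nontrivial before. The same argument works in every quotient.

Apply this construction to $\kappa(d,e)$ for $j=0,1,2$. If $\kappa(d,f)$ is then nontrivial, apply it to that element as well. We reach a quotient in which both elements are central and at least one is nontrivial.

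In this quotient, \eqref{eq:thin} and Lemma~\ref{lem:three}(i) show that $\alpha_{3j}(d)$, $\alpha_{3j}(e)$, and $\alpha_{3j}(f)$ have the same commutator with each element of $G_{34}$. The product of any two of them therefore lies in $G_{34}$. The element
\[
s=\alpha_{02}(e)\alpha_{21}(f)\alpha_{10}(d)=b_eb_fa_fa_d
\]
fixes $x_0$ and is conjugate to
\[
\bigl(\alpha_{30}(d)\alpha_{30}(e)\bigr)
\bigl(\alpha_{32}(e)\alpha_{32}(f)\bigr)
\bigl(\alpha_{31}(f)\alpha_{31}(d)\bigr)\in G_{34}.
\]
Hence $s=1$, and $b_eb_f=a_da_f$ is central in $G_{012}$. It follows that $\kappa(d,e)=\kappa(d,f)=\kappa(f,f)=1$, a contradiction.
\end{proof}

We produce the hypothesis of the lemma by a fixed-point count in a finite $2$-group, in the spirit of Gleason's proof.

\begin{proof}[Proof of Theorem~\ref{thm:main} for Boolean planes]
Fix a line $0\in I$ and distinct $x_0,x_1,x_2\in X$. For $j\ne0$, let $s_j$ be the image of $x_2$ under the element of $G_{0j}$ taking $x_0$ to $x_1$. That element also takes $x_1$ to $x_0$, so \eqref{eq:goal} will follow if $s_j=s_k$ for all $j,k\ne0$.

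Interchange $P$ and $Q$. The three pairs among $x_0,x_1,x_2$ give three regular groups of permutations of $I$. In each, take the elements sending $0$ to $j$ and to $k$. These six elements generate a finite $2$-group. The orbit of $0$ has even size, so the stabilizer of $0$ fixes a second line $l$.

We show that $s_j=s_l$, and may assume $j\ne l$. The three elements sending $0$ to $j$ all send $l$ to the same line $r$. Let $d,e,f$ be as in Lemma~\ref{lem:boolean} for the points $(0,x_0),(j,x_1),(l,x_2)$. Since the three groups are abelian of exponent $2$, the projections act as follows:
\[
\begin{array}{ll}
x_0\to x_1\text{ along }d:& 0\mapsto j,\quad l\mapsto r,\\
x_0\to x_2\text{ along }e:& 0\mapsto l,\quad j\mapsto r,\\
x_1\to x_2\text{ along }f:& j\mapsto l,\quad 0\mapsto r.
\end{array}
\]
For fixed $g\in\{d,e,f\}$ the $\alpha_{pq}(g)$ form a regular group, so each row gives $\alpha_{r0}(g)=\alpha_{lj}(g)$. By Lemma~\ref{lem:boolean}, $\alpha_{j0}(d)$ and $\alpha_{l0}(e)$ commute. Evaluating at $x_0$ gives
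\[
s_j=\alpha_{j0}(d)x_2=\alpha_{l0}(e)x_1=s_l .
\]
Likewise $s_k=s_l$. This completes the proof of Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:projective}]
The first assertion follows by applying Theorem~\ref{thm:main}, and its classical converse, to each line at infinity. In any affine part of a Fano plane, all parallelograms have parallel diagonals. Thus $\alpha_{ij}(d)\alpha_{ij}(e)^{-1}$ has square $1$ for all $d,e$, including $e=Q$. Hence the $\alpha_{ij}(d)$ commute for each pair $i,j$ and each choice of $P,Q$, which is the little Pappus axiom.
\end{proof}

\end{document}
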